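\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[mathscr]{euscript}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{cons}[theo]{Construction}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\opp}{^{\mathrm{op}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Et}{\mathrm{Et}}
\newcommand{\Fin}{\mathrm{Fin}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\h}{\widehat}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\ZZ}{\mathbb{Z}}
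\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GQ}{G_{\mathbb{Q}}}
\newcommand{\pgt}{\widehat{\mathrm{GT}}}
\newcommand{\pab}{\mathscr{P}a\mathscr{B}}
\newcommand{\ips}{\widehat{\mathbf{S}}}
\newcommand{\hB}{\widehat{\mathrm{B}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Fb}{\overline{\mathcal{F}}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cS}{\mathscr{S}}

\title[Grothendieck-Teichm\"uller symmetries in all genera]{The Grothendieck-Teichm\"uller group and the \'etale homotopy type of the moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the action of the absolute Galois group of $\QQ$ on the profinite \'etale homotopy types of the moduli stacks of smooth and of stable curves to an action of the profinite Grothendieck-Teichm\"uller group, in every genus and coherently with respect to gluing. We do the same for the modular operad of surfaces with boundary. Goodness of the mapping class groups is not assumed.
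\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this paper is the action of the Grothendieck-Teichm\"uller group on the homotopy types of the moduli spaces of curves of arbitrary genus. In \cite{Hor17,Hor16}, Horel determines the homotopy automorphisms of the profinite and pro-$p$ completions of the little $2$-disks operad. His method has three steps. One computes with an operad of braid groupoids, one passes to homotopy types using the goodness of the pure braid groups, and one transports the action to objects that depend functorially on the completed operad. We show that the tower of all moduli spaces of curves is one of these objects.

Drinfel'd's profinite group $\pgt$ contains $\GQ=\mathrm{Gal}(\Qb/\QQ)$ and is defined by equations in genus zero \cite{Dri90,Iha94}. Following Grothendieck \cite{Gro97}, Drinfel'd expected it to act on the Teichm\"uller tower in every genus. For a stack $X$ over $\QQ$, let $\Et(X)$ be the profinite \'etale homotopy type of $X_{\Qb}$, with its action of $\GQ$. The homotopical form of the problem asks whether the Galois action on the \'etale homotopy types of the moduli stacks of curves extends to $\pgt$, compatibly with the maps between them. Our first theorem says that it does. Actions are always homotopy coherent actions of discrete groups, and a weak modular operad is a homotopy coherent modular operad (see Section \ref{sec: modular}).

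\begin{theo}\label{theo: unframed}
The action of $\GQ$ on the weak modular operad
\[\{\Et(\Mb_{g,n})\}_{2g-2+n>0}\]
extends to an action of $\pgt$. So does its action on the spaces $\Et(\M_{g,n})$, in such a way that the inclusions $\M_{g,n}\to\Mb_{g,n}$, the permutations of the marked points and the forgetful maps $\M_{g,n+1}\to\M_{g,n}$ are coherently equivariant.
\end{theo}

\begin{coro}\label{coro: cohomology}
For all $g$, $n$ with $2g-2+n>0$ and every prime $\ell$, the representations of $\GQ$ on
\[H^*_{\mathrm{\acute et}}(\M_{g,n}\otimes\Qb,\ZZ_\ell)\quad\text{and}\quad H^*_{\mathrm{\acute et}}(\Mb_{g,n}\otimes\Qb,\ZZ_\ell)\]
extend to continuous representations of $\pgt$. The extensions are compatible with cup products and with pullback along the maps of Theorem \ref{theo: unframed}.
\end{coro}

These cohomology groups are in general not of Tate type (see \cite{FP13}), so the extensions cannot be obtained from the cyclotomic character.

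There is also a framed version. Let $\cS$ be the modular operad of oriented surfaces of negative Euler characteristic with parametrized boundary. The space $\cS(g,n)$ is a classifying space for the mapping class group of a surface of genus $g$ with $n$ boundary components. Its profinite completion is $\Et(\F_{g,n})$, where $\F_{g,n}$ is the stack of smooth curves with $n$ marked points and a nonzero tangent vector at each of them.

\begin{theo}\label{theo: framed}
The group $\pgt$ acts on the weak modular operad $\h{\cS}$, and this action is faithful in the homotopy category. On each $\h{\cS}(g,n)\simeq\Et(\F_{g,n})$, it extends the natural action of $\GQ$.
\end{theo}

In genus zero, actions of $\pgt$ on the completed operads of framed surfaces and of stable curves were constructed by Boavida de Brito, Horel and Robertson \cite{BHR19}. In higher genus, the closest earlier result is the following. It concerns the subgroup of $\pgt$ introduced by Nakamura and Schneps \cite{NS00}, after work of Hatcher, Lochak and Schneps \cite{HLS00}.

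\begin{theo}[Basualdo Bonatto--Robertson, \cite{BR26}]
The Nakamura--Schneps subgroup of $\pgt$ acts faithfully, by homotopy automorphisms, on the modular $\infty$-operad of profinite homotopy $1$-types associated to the surface operad.
\end{theo}

At the level of fundamental groups, Boggi \cite{Bog20} obtains an action of all of $\pgt$ on the tower of profinite mapping class groups and outer homomorphisms. Lochak, Nakamura and Schneps \cite{LNS26} give explicit formulas for an action when there is at most one marked point. These results rest on presentations by generators and relations, which only control the $1$-type. The space $\Et(\M_{g,n})$ is a $1$-type exactly when the mapping class group is good in the sense of Serre. This is known in genus at most $2$ and is open in general. As far as we know, no extension of the Galois action to $\pgt$ was available in arbitrary genus, even for the individual spaces $\Et(\M_{g,n})$ or their cohomology.

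We replace presentations by a resolution. A curve with a nonconstant function is a branched cover of the line, so the moduli spaces of such pairs are quasi-finite over spaces of configurations of points. Their homotopy types are governed by braid groups, and Theorem \ref{theo: Hurwitz} shows that $\pgt$ acts on the whole diagram that they form. The Riemann--Roch theorem then shows that, in the limit, the function is a contractible choice.

Several of the ingredients have a history. The use of linear spaces of functions to give Hurwitz models of $\F_{g,n}$ for $n\geq1$ is due to Bianchi \cite{Bia23}. The principle that a rational function is a contractible choice is that of Gaitsgory \cite{Gai13}. The passage between operads and categories of configurations comes from Boavida de Brito and Weiss \cite{BW18}, and profinite exit path categories from Barwick, Glasman and Haine \cite{BGH18}. In the framed case we use root stacks, following \cite{CSST17}; a related logarithmic model of the surface operad is due to Vaintrob \cite{Vai19}.

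\section{Profinite stratified homotopy theory}

We write $\ips$ for the $\infty$-category of profinite spaces, that is, of pro-objects in $\pi$-finite spaces. Profinite completion $X\mapsto\h X$ is a left adjoint and hence preserves colimits. A map in $\ips$ is an equivalence if and only if it induces an equivalence on categories of finite covering spaces and an isomorphism on cohomology with finite local coefficients \cite{Qui08,BHH17}. Limits and colimits of spaces are homotopy limits and colimits.

By a stack we mean a separated Deligne--Mumford stack of finite type over $\QQ$ or $\Qb$. Points and \'etale sheaves are always taken over $\Qb$. We fix an embedding $\Qb\subset\CC$. The comparison theorem identifies $\Et(X)$ with the profinite completion of the homotopy type of the analytic stack $X(\CC)$, naturally in $X$ \cite{AM69,Oda97,Car21}.

A stratification of $X$ is a continuous map to a finite poset. The strata are the connected components of its fibers. We call a sheaf of finite sets \emph{constructible} if it is locally constant on each stratum of the given stratification. The \emph{exit path category} $\Pi(X)$ has as objects the points of $X$. A morphism $x\to y$ is a natural transformation from the stalk at $x$ to the stalk at $y$, both viewed as functors on constructible sheaves. This construction is functorial for maps that send strata into strata.

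The category $\Pi(X)$ is a \emph{profinite category}: it is enriched in profinite sets and has finitely many isomorphism classes of objects. For such a category $C$, we let $\hB C\in\ips$ be the cofiltered limit of the completed classifying spaces of the finite categories that receive a continuous functor from $C$. Its cohomology is computed by continuous cochains on the nerve of any equivalent profinite category with finitely many objects.

For a point $y$, let $p_y:\widetilde Z_y\to X$ be the pro-universal cover of the stratum of $y$, based at $y$. For a point $x$, let $X_{(x)}$ be the strict henselization. We put
\[L(x,y)=\widetilde Z_y\times_XX_{(x)}.\]

\begin{defi}
A stratified stack $X$ is \emph{good} if the following hold for all points $x$ and $y$.
\begin{enumerate}
\item For each $n\geq1$, the sheaf $(p_y)_*\ZZ/n$ is a filtered colimit of constructible sheaves.
\item The cover $\widetilde Z_y$ and the connected components of $L(x,y)$ are simply connected and have no higher cohomology with finite coefficients.
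\end{enumerate}
\end{defi}

The first half of the next proposition is a case of the exodromy theorem of \cite{BGH18}. The second half is an effaceability argument of the kind used by Nori \cite{Nor02}.

\begin{prop}\label{prop: good}
Let $X$ be good. Then $\Hom_{\Pi(X)}(x,y)=\pi_0L(x,y)$, and constructible sheaves are the same as continuous functors from $\Pi(X)$ to finite sets. Moreover, there is an equivalence
\[\Et(X)\to\hB\Pi(X)\]
which is natural in $X$, and is $\GQ$-equivariant when $X$ and its stratification are defined over $\QQ$.
\end{prop}

\begin{proof}
Consider the category of sheaves that are filtered colimits of constructible ones. Such a sheaf becomes constant on $\widetilde Z_y$. By (1), the stalk functor at $y$ therefore has the right adjoint $E\mapsto(p_y)_*E$. The stalk of $(p_y)_*E$ at $x$ is the set of continuous maps $\pi_0L(x,y)\to E$. By adjunction, a morphism $x\to y$ is a map from this set to $E$ that is natural in $E$, that is, a point of $\pi_0L(x,y)$. Now choose one point in each stratum. The stalk functors at these points are exact and jointly conservative. By Beck's theorem, our sheaves are the coalgebras for the associated comonad, and these are the continuous functors from $\Pi(X)$ to discrete sets.

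A continuous functor from $\Pi(X)$ to a finite category $C$ thus gives a morphism from the \'etale topos of $X$ to the topos of functors from $C$ to sets. Passing to shapes and then to the limit defines the map in the statement. It depends only on the stratified topos, which gives naturality and equivariance.

A constructible sheaf is locally constant if and only if all its specialization maps are bijective. Hence the two sides have the same finite covers. It remains to see that
\[H^*(\Pi(X),A)\to H^*(X,A)\]
is an isomorphism for every constructible abelian sheaf $A$. This is a map of $\delta$-functors which is bijective in degree $0$, so it suffices to show that both are effaceable. For the source, one uses the functors coinduced from the objects of a finite category. For the target, we embed $A$ in $\bigoplus_y(p_y)_*A_y$, with one $y$ in each stratum. By (2), the higher direct images of $A_y$ under $p_y$ vanish, and so $H^i(X,(p_y)_*A_y)=H^i(\widetilde Z_y,A_y)=0$ for $i>0$. By (1), every class of positive degree already dies in a constructible subsheaf of the sum.
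\end{proof}

\begin{prop}\label{prop: quasi-finite}
Let $\beta:X\to Y$ be a separated quasi-finite morphism of schemes, with $Y$ good. Assume that the preimage of each stratum $T$ receives a universal homeomorphism from a finite \'etale $T$-scheme. Then $X$ is good for the induced stratification. For points $b$ of $Y$ and $y$ of $X$, the map
\[\coprod_{\beta(x)=b}\Hom_{\Pi(X)}(x,y)\to\Hom_{\Pi(Y)}(b,\beta(y))\]
is injective with open and closed image.
\end{prop}

\begin{proof}
Universal homeomorphisms do not change the \'etale topos, so we may identify $\widetilde Z_y$ with $\widetilde Z_{\beta(y)}$. By Zariski's main theorem, $X$ is open in a finite $Y$-scheme $\overline X$. It follows that $\coprod_{\beta(x)=b}X_{(x)}$ is open and closed in $X\times_YY_{(b)}$. Hence $\coprod_xL(x,y)$ is open and closed in $L(b,\beta(y))$, which gives (2).

For a stratum $T$ of $Y$, the preimage $X_T$ is finite over $T$, so it is open and closed in $\overline X_T$. The direct image to $T$ of $((p_y)_*\ZZ/n)|_{X_T}$ is therefore a direct summand of $((p_{\beta(y)})_*\ZZ/n)|_T$. The same holds at each finite level of the cover $\widetilde Z_y$. Since direct image along a finite \'etale map detects local constancy, we get (1). The last assertion now follows from Proposition \ref{prop: good}.
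\end{proof}

In the situation of this proposition, a topological exit path from $b$ to $\beta(y)$ belongs to $\Hom(x,y)$ exactly when its lift through $y$ converges to $x$.

\section{Automorphisms of the exit path categories}

\subsection{Parenthesized braids}

Let $\pab$ be the operad of parenthesized braids, indexed by finite sets, with $\pab(\varnothing)=\ast$. The objects of $\pab(S)$ are the parenthesized orderings of $S$. As in \cite{Hor17,Hor16}, we take $\pgt$ to be the group of automorphisms of the profinite completion $\h{\pab}$ that are the identity on objects; see \cite[Section 11.1]{Fre17} and \cite[Section 7]{Hor17} for the comparison with Drinfel'd's equations. We write $w(u)$ for the operadic composite of $w\in\pab(S)$ with a family $u=(u_s)_{s\in S}$. We denote by $\theta$ the object $(12)$ of $\pab(\{1,2\})$.

\begin{cons}
Let $B$ be a finite set. We define a profinite category $\cP(B)$. An object is a pair $(S,w)$, where $S$ is a partition of $B$ and $w$ is an object of $\pab(S)$. There are morphisms $(S,w)\to(S',w')$ only if $S'$ refines $S$. In that case, let $S'_s$ be the set of blocks of $S'$ contained in $s\in S$. A morphism is represented by a pair
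\[(u,\gamma),\qquad u\in\prod_{s\in S}\pab(S'_s),\qquad\gamma:w(u)\to w'\ \text{ in }\h{\pab}(S').\]
We identify $(u',\gamma)$ with $(u,\gamma\circ\id_w(\delta))$ for every $\delta:u\to u'$ in $\prod_s\h{\pab}(S'_s)$. Composition is given by
\[(v,\gamma')\circ(u,\gamma)=(u(v),\gamma'\circ\gamma(\id_v)).\]
A map $\alpha:B'\to B$ induces a functor $\alpha^*:\cP(B)\to\cP(B')$, which deletes the blocks that do not meet the image of $\alpha$. We obtain a diagram $\cP$ indexed by $\Fin\opp$, on which $\pgt$ acts strictly and continuously.
\end{cons}

The objects of $\cP(B)$ with the discrete partition span a copy of $\h{\pab}(B)$. We call them \emph{generic}. We write $e_{w,u}$ for the morphism represented by $(u,\id)$. Every morphism is some $e_{w,u}$ followed by an isomorphism. If $B$ is nonempty, the partition with one block gives an initial object.

\begin{lemm}\label{lemm: factorization}
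For $x=(S,w)$ in $\cP(B)$, restriction to the blocks is an equivalence
\[x\downarrow\cP(B)\to\prod_{s\in S}\cP(s).\]
\end{lemm}

\begin{proof}
Operadic composition with $w$ defines a section $u\mapsto e_{w,u}$ of this functor. Being a section, it is faithful, and it is essentially surjective by the preceding remark. A morphism $(v,\gamma)$ from $e_{w,u}$ to $e_{w,u'}$ under $x$ satisfies $(u(v),\gamma)\sim(u',\id)$. This means that $\gamma=\id_w(\delta)$ for some $\delta$, so the section is full.
\end{proof}

Consider pairs $(Q,\theta_Q)$, where $Q$ is a pseudofunctor from $\Fin\opp$ to profinite categories and $\theta_Q$ is an object of $Q(\{1,2\})$. An equivalence of pairs is a pseudonatural equivalence together with an isomorphism between the chosen objects. Let $\mathfrak C$ be the $2$-groupoid of pairs that are equivalent to $(\cP,\theta)$. The following is the form of Horel's computation that we need.

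\begin{prop}\label{prop: rigidity}
The action of $\pgt$ on $(\cP,\theta)$ induces an equivalence $\mathrm B\pgt\simeq\mathfrak C$.
\end{prop}

\begin{proof}
Let $\varphi$ be a self-equivalence of $\cP$ and let $\eta_\theta:\varphi(\theta)\to\theta$ be an isomorphism. We omit the coherence isomorphisms $\varphi\alpha^*\cong\alpha^*\varphi$ from the notation. If $|S|\geq2$, each $w\in\pab(S)$ is uniquely of the form $\theta(w_1,w_2)$. This determines a map $\pi_w:S\to\{1,2\}$ and a morphism $e_w=e_{\theta,(w_1,w_2)}:\pi_w^*\theta\to w$. We claim that $\eta_\theta$ extends uniquely to a family of isomorphisms $\eta_x:\varphi(x)\to x$ such that, for all $\alpha$, $x$ and $w$,
\begin{equation}\label{eq: eta}
\alpha^*\eta_x=\eta_{\alpha^*x}\qquad\text{and}\qquad\eta_w\circ\varphi(e_w)=e_w\circ\pi_w^*\eta_\theta.
\end{equation}

We first define $\eta_w$ for generic $w\in\cP(S)$, by induction on $|S|$. If $|S|\leq1$, the category $\cP(S)$ is trivial. Otherwise, $\varphi(e_w)\circ(\pi_w^*\eta_\theta)^{-1}$ and $e_w$ are two objects under $\pi_w^*\theta$. By Lemma \ref{lemm: factorization}, there is exactly one isomorphism $\eta_w$ between them that restricts to $\eta_{w_1}$ and $\eta_{w_2}$. Let $\alpha:S'\to S$ be injective. If its image lies in one fiber of $\pi_w$, then $\alpha^*\eta_w=\eta_{\alpha^*w}$ by induction. If not, then $\alpha^*e_w=e_{\alpha^*w}$, and by induction $\alpha^*\eta_w$ has the property that defines $\eta_{\alpha^*w}$. Finally, every object is of the form $\pi^*w$ with $\pi$ surjective and $w$ generic, uniquely up to relabelling, and we must put $\eta_{\pi^*w}=\pi^*\eta_w$. This proves the claim.

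After conjugating by $\eta$, we may assume that $\varphi$ is strictly natural, is the identity on objects, and fixes each $e_w$. We show by induction on $|S|$ that it fixes $e_{w,u}$ for each object $(S,w)=\pi^*w$. For $|S|=1$, this is the unique morphism out of an initial object. For $w=\theta(w_1,w_2)$, it is a morphism from $\pi^*e_w$ to $e_{w(u)}$ under $\pi^*\pi_w^*\theta$. By Lemma \ref{lemm: factorization}, it is determined by its restrictions to the two blocks, which are fixed by induction.

Now let $\gamma:w\to w'$ and $\delta_s:u_s\to u'_s$ be morphisms of $\h{\pab}$ of positive arity. By the same lemma, $\gamma(\delta)$ is the unique morphism that restricts to the $\delta_s$ and satisfies
\[\gamma(\delta)\circ e_{w,u}=e_{w',u'}\circ\pi^*\gamma.\]
Thus $\varphi$ commutes with these operadic compositions. It commutes with composition with the nullary operation because it is natural for injections. Hence it restricts to an element of $\pgt$. It agrees with this element on the isomorphisms and on the $e_{w,u}$, and so on all of $\cP$.

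Lastly, an isomorphism in $\mathfrak C$ between two elements of $\pgt$ is a family satisfying \eqref{eq: eta} with $\eta_\theta=\id$. By uniqueness, it is the identity.
\end{proof}

\subsection{Comparison with affine space}

We stratify $\A^B$ by the diagonals. The stratum of a partition $S$ is the configuration space $\Conf_S$ of $\A^1$.

\begin{prop}\label{prop: affine space}
The stratified scheme $\A^B$ is good. The diagram $B\mapsto\Pi(\A^B)$, with the object $(0,1)$ of $\Pi(\A^2)$, is equivalent to $(\cP,\theta)$.
\end{prop}

\begin{proof}
The stratification of $\CC^B$ is locally a product along each stratum, which gives (1). The space $\Conf_{S'}(\CC)$ is aspherical, and its fundamental group is the pure braid group $P_{S'}$, which is good \cite[Corollary 5.11]{Hor17}. Near a point $x$ with a coarser partition $S$, this stratum is homotopy equivalent to $\prod_s\Conf_{S'_s}(\CC)$. The fundamental group $\prod_sP_{S'_s}$ of this product is also good. It is a retract of $P_{S'}$ by deletion of strands, so its completion injects in $\h P_{S'}$. The comparison theorem now gives (2). It also identifies $\pi_0L(x,y)$ with the quotient of a $\h P_{S'}$-torsor by $\prod_s\h P_{S'_s}$.

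Send $(S,w)$ to any rational configuration whose points occur on the real line in the order given by $w$. Two choices are joined by a straight path. Send $(u,\gamma)$ to the exit path that separates the clusters along the real line in the order given by $u$, followed by the braid $\gamma$. This is compatible with composition and with the functors $\alpha^*$, as one checks on the dense subset of ordinary braids. It is essentially surjective, and it is fully faithful by our description of $\pi_0L(x,y)$.
\end{proof}

We refer to $(\Pi(\A^\bullet),(0,1))$ as the \emph{geometric} object of $\mathfrak C$.

\begin{coro}\label{coro: transport}
Let $\Phi$ be a functor from $\mathfrak C$ to an $\infty$-category. The action of $\GQ$ on the value of $\Phi$ at the geometric object extends along the usual embedding $\GQ\to\pgt$.
\end{coro}

\begin{proof}
The group $\GQ$ acts on the geometric object, so Proposition \ref{prop: rigidity} gives a homomorphism $\GQ\to\pgt$ along which the action extends. An element of $\pgt$ is determined by its outer action on $\h F_2=\ker(\h P_3\to\h P_2)$. For the image of $\sigma\in\GQ$, this is the outer action of $\sigma$ on the fundamental group of $\A^1-\{0,1\}$. The homomorphism is therefore the one of \cite{Dri90,Iha94}.
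\end{proof}

\section{Weak modular operads}\label{sec: modular}

A \emph{type} is a finite family $\tau=(g_a,I_a)_{a\in A}$ of integers $g_a\geq0$ and finite sets $I_a$ with $2g_a-2+|I_a|>0$. We put $I=\coprod_aI_a$ and $\Mb_\tau=\prod_a\Mb_{g_a,I_a}$. We view a point of $\Mb_\tau$ as a stable curve whose connected components are indexed by $A$.

Types are the objects of a category $\cG$. A morphism $\tau\to\tau'$ consists in discarding some components, gluing some disjoint pairs of the remaining marked points, and identifying the type of the result with $\tau'$. This is the category of operators of the colored operad whose algebras are the modular operads of \cite{GK98}.

\begin{defi}
A \emph{weak modular operad} in an $\infty$-category with products is a functor $X$ on $\cG$ such that the maps $X(\tau)\to\prod_aX(g_a,I_a)$ are equivalences.
\end{defi}

By the K\"unneth theorem, $\tau\mapsto\Et(\Mb_\tau)$ is a weak modular operad in $\ips$. In order to treat the open moduli spaces at the same time, we enlarge $\cG$ to a category $\cT$. An object of $\cT$ is a pair $(\tau,Z)$, where $Z\subset\Mb_\tau$ is a reduced locally closed union of strata of the stratification by dual graphs. A morphism $(\tau,Z)\to(\tau',Z')$ consists in discarding components, gluing pairs of marked points and forgetting marked points. We require that it turn each curve of $Z$ into a stable curve belonging to $Z'$. Theorem \ref{theo: unframed} is obtained by restricting the following statement to subcategories of $\cT$.

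\begin{theo}\label{theo: main}
The action of $\GQ$ on the functor $\cT\to\ips$ given by $(\tau,Z)\mapsto\Et(Z)$ extends to an action of $\pgt$.
\end{theo}

The proof occupies the next two sections.

\section{Curves with a function}

\subsection{The moduli spaces}

Let $\Lambda$ be the category whose objects are tuples $\lambda=(\tau,Z,J\subset K)$, where $(\tau,Z)$ is in $\cT$ and $K$ is a finite set over $A$. A morphism $\lambda\to\lambda'$ consists of a morphism of $\cT$, retaining the components in $A_0\subset A$, and an injection $K'\to K|_{A_0}$ over $A'$ such that $J|_{A_0}$ is contained in the image of $J'$. The functor $\Lambda\to\cT$ is an opfibration. Within a fiber, the morphisms enlarge $J$ and shrink $K$.

\begin{cons}
For $m\geq3$, let $V_m(\lambda)$ be the stack over $\QQ$ that classifies the following data:
\begin{itemize}
\item a curve $C$ in $Z$;
\item an injection over $A$ of $K$ into the smooth unmarked locus $C^\circ$, such that each irreducible component of $C$ contains at least $m$ points of $J$;
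\item a scalar $c$ and a section $f\in H^0(C,\mathcal O(J))$ that takes the value $c$ at all the marked points and is not constant on any irreducible component.
\end{itemize}
This is a functor of $\lambda$. Indeed, $f$ descends to a glued curve because it has the same value at all the marked points, and it remains a section when $J$ is enlarged. There are natural maps $V_{m+1}(\lambda)\to V_m(\lambda)\to Z$.
\end{cons}

The function $f$ need not have a pole at each point of $J$, so its degree can drop. We correct this as follows. The sections $f$ and $1$ of $\mathcal O(J)$ define a divisor
\[\widetilde C=\{t_0f=t_1\cdot1\}\subset C\times\PP^1.\]
It is the union of the graph of $f$ and of the lines $\{p\}\times\PP^1$, for those $p\in J$ at which $f$ is regular. We call these lines \emph{tails}. The curves $\widetilde C$ form a family of nodal curves, finite and flat of degree $|J|$ over $\PP^1$. This map is \'etale over $\infty$, with fiber $J$. An automorphism of the data fixes this fiber and is therefore trivial. So $V_m(\lambda)$ is a separated algebraic space.

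Since $m\geq3$, a component of $C$ on which $f$ has degree $1$ carries at least two tails. The tails are therefore exactly the irreducible components of $\widetilde C$ that have degree $1$ and contain a single node.

For a point $v$ of $V_m(\lambda)$, let $\Sigma(v)\subset\A^1$ be the finite set consisting of $c$, of $f(K-J)$, and of the points over which $\widetilde C$ is not \'etale. It is the support of a relative effective divisor, namely the sum of the discriminant and of some sections. For a nonempty finite set $B$, we let
\[V_m(\lambda)_B=\{(v,z)\in V_m(\lambda)\times\A^B\mid\Sigma(v)\subset z(B)\},\]
a closed subspace with its reduced structure. The maps induced by morphisms of $\Lambda$ can only shrink $\Sigma(v)$. Hence $V_m(\lambda)_B$ is a functor of $m$ and $\lambda$, and is contravariant in $B$ for surjections.

\subsection{Branched covers}

We now describe these spaces in terms of an arbitrary object $Q$ of $\mathfrak C$. The partition underlying an object of $Q(B)$ is intrinsic: $i$ and $j$ lie in the same block when the restriction to $\{i,j\}$ is initial.

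For $b\in Q(B)$, let $Q_b$ be the homotopy fiber over $b$ of
\[Q(B\sqcup\{\ast\})\to Q(B).\]
Up to isomorphism, it has one \emph{special} object for each block of $b$, and one \emph{generic} object, for which $\{\ast\}$ is a block. In the geometric case, $Q_b$ is the exit path category of $\A^1$ stratified by the points $b_i$. This follows from the description of morphisms in Proposition \ref{prop: affine space} and the exact sequence
\[1\to\h F_S\to\h P_{S\sqcup\{\ast\}}\to\h P_S\to1.\]

A \emph{cover} over $b$ is a continuous functor $D:Q_b\opp\to\Fin$ for which the maps from the generic value to the special values are surjective. In the geometric case, the Riemann existence theorem identifies covers with seminormal curves that are finite over $\A^1$ and \'etale away from the $b_i$. The functor $D$ records the fibers of such a curve.

The irreducible components of the curve are the orbits of the automorphism group of a generic object $p$ on $D(p)$. The branches over a special object $s$ are the orbits of the stabilizer of a morphism $s\to p$, and the ramification indices are the sizes of these orbits. We use these descriptions as definitions for general $Q$.

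\begin{cons}
Let $e:b\to b'$ be a morphism of $Q(B)$ and let $D'$ be a cover over $b'$. For $p\in Q_b$, we put
\[(e_!D')(p)=\colim_{p\to p'}D'(p'),\]
where the colimit of sets is taken over the objects $p'$ of $Q_{b'}$ equipped with a morphism $p\to p'$ lying over $e$. By Lemma \ref{lemm: factorization}, these form a category equivalent to $Q_{b'|_s}$. Here $s$ is the block corresponding to $p$, and is empty if $p$ is generic. In the geometric case, and for a short exit path $e$, the set $(e_!D')(p)$ is thus the set of connected components of the preimage of a small disk around $p$. In particular, $e_!D'$ is a cover, and the canonical map $e_!e'_!\to(e'\circ e)_!$ is an isomorphism.

An element of $D'$ at the special object of a label $i\in B$ determines an element of $e_!D'$ at the special object of $i$. Finally, let $o$ be the morphism from the initial object to $b$. We define the set of \emph{ends} of $D$ to be the set of irreducible components of $o_!D$. Geometrically, it is the set of points at infinity. The covers $D'$ and $e_!D'$ have the same ends.
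\end{cons}

A \emph{decoration} of $D$ consists of a labelling of the ends by $J$, a block $c$ of $b$, and an element of a special value of $D$ for each element of $I\sqcup(K-J)$. Decorations are transported by $e_!$, and decorated covers have no nontrivial automorphisms. We call a decorated cover \emph{admissible} for $(m,\lambda)$ if the following conditions hold.
\begin{enumerate}
\item The degree is $|J|$ and each point has at most two branches.
\item The points labelled by $I\sqcup(K-J)$ are distinct, have one branch and do not lie on tails. Those labelled by $I$ lie over $c$.
\item Remove the tails, and move the label of the end of each tail to its point of attachment. The result is a stable $I$-pointed curve of type $\tau$, whose dual graph is one of those of $Z$. The labels $K$ are distributed among its connected components according to $K\to A$, with at least $m$ labels of $J$ on each irreducible component.
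\end{enumerate}
The genera in (3) are defined by the Riemann--Hurwitz formula, so these conditions make sense for every $Q$.

\begin{defi}
The profinite category $\cH_m(\lambda)_B(Q)$ has as objects the pairs $(b,D)$, where $b\in Q(B)$ and $D$ is an isomorphism class of admissible decorated covers over $b$. A morphism $(b,D)\to(b',D')$ is a morphism $e:b\to b'$ such that $e_!D'\cong D$.
\end{defi}

\begin{prop}\label{prop: exit paths of V}
The space $V_m(\lambda)_B$ is a scheme, and it is good for the stratification pulled back from $\A^B$. Sending a point to the decorated cover defined by $\widetilde C$ gives a $\GQ$-equivariant isomorphism
\[\Pi(V_m(\lambda)_B)\cong\cH_m(\lambda)_B(\Pi(\A^\bullet)).\]
\end{prop}

\begin{proof}
Put $X=V_m(\lambda)_B$. One recovers $C$, $K$ and $f$ from $\widetilde C$ by removing the tails. Hence the points of $X$ over $b$ correspond bijectively and $\GQ$-equivariantly to the admissible decorated covers over $b$. In particular, $X$ is separated and quasi-finite over $\A^B$, so it is a scheme.

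Over a stratum $T$ of $\A^B$, the admissible covers form a finite \'etale $T$-scheme $H$. Since they have no automorphisms, $H$ carries a universal family, which is topologically locally trivial. Removing its tails gives a bijective map $H\to X_T$. This map is finite because $H$ is finite over $T$, so it is a universal homeomorphism. Proposition \ref{prop: quasi-finite} therefore applies.

It remains to prove the following. Let $x$ and $y$ be points over $b$ and $b'$, with covers $D_x$ and $D_y$. Then $e:b\to b'$ lies in $\Hom(x,y)$ if and only if $e_!D_y\cong D_x$. When $e$ is an isomorphism, this holds by the definition of $H$. We may therefore assume that $e$ is a short linear exit path $t\mapsto b+tu$, for a vector $u$. After a finite base change in $t$, its lift through $y$ is a family of points of $X$ over a punctured disk.

The maps $\widetilde C_t\to\PP^1$, marked by $I\sqcup(K-J)$, are stable. After a further base change they have a stable limit $C'\to\PP^1$, by the properness of the moduli of stable maps \cite{FP97}. Smoothing nodes does not change the set of connected components of the preimage of a small disk. Consequently, $e_!D_y$ is the cover obtained from $C'$ by collapsing each connected component of a fiber to a seminormal point. If the family converges to $x$, then $C'=\widetilde C_x$ by the uniqueness of stable limits, and so $e_!D_y\cong D_x$.

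Conversely, assume that $e_!D_y\cong D_x$. Collapsing a connected curve of arithmetic genus $h$ to a seminormal point increases $\chi(\mathcal O)$ by $h$. But $C'$, $\widetilde C_y$ and $\widetilde C_x$ all have $\chi(\mathcal O)=\sum_a(1-g_a)$. So each collapsed curve is a tree of rational curves. Its image in $\widetilde C_x$ is either an unmarked node or a smooth point with at most one marking. Such a tree has at most two attaching or marked points, which contradicts stability. Nothing is collapsed, and $C'=\widetilde C_x$.

Now stabilize the extended family with respect to the markings $I$. We get a family of stable curves with central fiber $C_x$. The sections labelled by $K$ extend and specialize to those of $x$. The function $f$ is a section of $\mathcal O(J)$ away from finitely many points of the central fiber, and it extends across them because the total space is Cohen--Macaulay. Thus the family converges to $x$ in $X$.
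\end{proof}

\begin{theo}\label{theo: Hurwitz}
The action of $\GQ$ on the functor $(m,\lambda,B)\mapsto\Et(V_m(\lambda)_B)$ extends to an action of $\pgt$.
\end{theo}

\begin{proof}
Under Proposition \ref{prop: exit paths of V}, the structure maps of the diagram are composites of the following operations on decorated covers.
\begin{itemize}
\item A surjection of sets of labels acts through the diagram $Q$, which identifies the corresponding categories $Q_b$.
\item Decreasing $m$ or enlarging $Z$ leaves the cover unchanged, and isomorphisms relabel the decoration.
\item Forgetting a point of $I$ or of $K-J$ omits it from the decoration.
\item Discarding components replaces $D$ by the subfunctor generated by the remaining ends.
\item Gluing two marked points identifies two elements of $D(c)$.
\item Moving $k$ from $K-J$ to $J$ adds a constant functor with one element, identifies its value at the special object of $k$ with the element labelled $k$, and gives the label $k$ to the new end.
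\end{itemize}
These operations are defined for every $Q$ in $\mathfrak C$ and commute with equivalences. They preserve admissibility and morphisms, and compose as they should, because this is so for the geometric object.

The functor $\cH_m(\lambda)_B(Q)\to Q(B)$ is faithful and lifts isomorphisms uniquely. All coherence isomorphisms therefore lift uniquely from $Q$, and $Q\mapsto\cH(Q)$ is a functor from $\mathfrak C$ to diagrams of profinite categories. By Propositions \ref{prop: good} and \ref{prop: exit paths of V}, the value of $\hB\cH$ at the geometric object is the diagram in the statement, with its Galois action. We conclude by Corollary \ref{coro: transport}.
\end{proof}

\section{Main theorem in the unframed case}

We have to remove the auxiliary choices. The lemmas of this section are statements about complex points. A map is called $n$-connected if its homotopy fibers are $n$-connected.

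\begin{lemm}\label{lemm: Ran}
For a stack $W$ over $V_m(\lambda)$, put $W_B=W\times_{V_m(\lambda)}V_m(\lambda)_B$. The map $\colim_BW_B\to W$ is an equivalence, where $B$ runs over the opposite of the category of nonempty finite sets and surjections.
\end{lemm}

\begin{proof}
By \'etale descent, we may assume that $W$ is a variety. Let $R_N$ be the space of nonempty subsets of $\CC$ with at most $N$ elements, and let $R=\bigcup_NR_N$ have the colimit topology. The space $R$ is weakly contractible \cite[3.4.1]{BD04}.

The latching object of our diagram at $B$ is the closed subvariety of $W_B$ on which $z$ is not injective, and the permutations of $B$ act freely on its complement. By equivariant triangulation, the homotopy colimit agrees with the ordinary colimit. The latter is
\[R_W=\{(v,T)\in W\times R\mid\Sigma(v)\subset T\}.\]
The set $\Sigma(v)$ depends continuously on $v$, being the support of a relative divisor. So $(v,T)\mapsto(v,T\cup\Sigma(v))$ is a retraction of $W\times R$ onto $R_W$ over $W$. The map $R_W\to W$ is thus a retract of the weak equivalence $W\times R\to W$.
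\end{proof}

\begin{lemm}\label{lemm: fibers}
Let $\{Y_\alpha\}$ be a diagram of stacks that are smooth and representable over a stack $Z$. If $\colim_\alpha(Y_\alpha)_z$ is $n$-connected for each $z\in Z(\CC)$, then $\colim_\alpha Y_\alpha\to Z$ is $n$-connected.
\end{lemm}

\begin{proof}
A smooth map $p$ is a topological submersion. Pullback of sheaves of spaces along $p$ therefore has a left adjoint $p_\sharp$, which commutes with base change \cite[Section 3]{Vol21}. So the stalk of $p_\sharp(\ast)$ at $z$ is the homotopy type of the fiber. By hypothesis, the sheaf $\colim_\alpha(p_\alpha)_\sharp(\ast)$ on the analytic stack $Z$ is $n$-connected. Since $Z$ is locally contractible, the constant sheaf functor has a left adjoint. This left adjoint sends $(p_\alpha)_\sharp(\ast)$ to $Y_\alpha$ and preserves colimits. It preserves $n$-connected maps because its right adjoint preserves $n$-truncated maps.
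\end{proof}

Fix a curve $C$ of type $\tau$. For an open subset $O\subset C^\circ$, let $U_m(O;J\subset K)$ be the space of injections $K\to O$ over $A$ with at least $m$ points of $J$ on each irreducible component of $C$. It is a functor on the fiber of $\Lambda\to\cT$.

\begin{lemm}\label{lemm: poles}
The space $\colim_{J\subset K}U_m(C^\circ;J\subset K)$ is contractible.
\end{lemm}

\begin{proof}
Write $U(O)$ for the analogous colimit for $O$. First let $O=C^\circ-F$, where $F\subset C^\circ$ is a finite set meeting every irreducible component. Choose $K_0\subset O$ with $m$ points on each component. There is an embedding $O\to O-K_0$ that is isotopic to the identity of $O$. After applying it, we can adjoin $K_0$ to any configuration. The natural zig-zag
\[(J,K)\leftarrow(J,K\sqcup K_0)\to(J\sqcup K_0,K\sqcup K_0)\leftarrow(K_0,K\sqcup K_0)\to(K_0,K_0)\]
then shows that the identity of $U(O)$ is homotopic to a constant map.

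The sets $F$ as above form a directed poset. For each configuration, those that avoid it form a nonempty directed poset. By \cite[Theorem A.3.1]{Lur17}, we have $U(C^\circ)\simeq\colim_FU(C^\circ-F)$. This is a colimit of contractible spaces over a contractible category.
\end{proof}

\begin{prop}\label{prop: connectivity}
For fixed $(\tau,Z)$, the connectivity of the map
\[\colim_{J\subset K}V_m(\tau,Z,J\subset K)\to Z\]
tends to infinity with $m$.
\end{prop}

\begin{proof}
Let $d=\sum_a(2g_a+2|I_a|)$ and take $m>d$. The line bundle $\omega_C(I-J)$ has negative degree on every irreducible component, so $H^1(C,\mathcal O(J-I))=0$. The pairs $(c,f)$ with $f-c\in H^0(C,\mathcal O(J-I))$ therefore form a vector bundle over the stack of pairs $(C,K)$. The space $V_m(\lambda)$ is open in this bundle, and is thus smooth over $Z$.

Suppose that $f$ is constant on a component, and let $J_0$ be the part of $J$ on that component. Then $f-c$ lies in $H^0(C,\mathcal O(J-J_0-I))$. By Riemann--Roch, the codimension of this subspace is
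\[|J_0|-h^1(C,\mathcal O(J-J_0-I))\geq m-h^1(C,\mathcal O(-I))\geq m-d.\]
So the fiber $V_m(\lambda)_C$ is the complement, in a vector bundle over the manifold $U_m(C^\circ;J\subset K)$, of a closed subvariety of codimension at least $m-d$. By general position, the connectivity of $V_m(\lambda)_C\to U_m(C^\circ;J\subset K)$ tends to infinity with $m$, uniformly in $C$, $J$ and $K$. Colimits preserve the connectivity of maps, so the result follows from Lemmas \ref{lemm: poles} and \ref{lemm: fibers}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo: main}]
Define functors $\cT\to\ips$ by
\[Y_m(\tau,Z)=\colim_{J\subset K}\ \colim_B\ \Et(V_m(\tau,Z,J\subset K)_B),\qquad Y=\lim_mY_m.\]
The outer colimit is a left Kan extension along the opfibration $\Lambda\to\cT$. By Theorem \ref{theo: Hurwitz}, the action of $\GQ$ on the tower $\{Y_m\}$, and hence on $Y$, extends to $\pgt$.

The maps $V_m(\lambda)_B\to Z$ are defined over $\QQ$. They induce compatible $\GQ$-equivariant natural maps $Y_m(\tau,Z)\to\Et(Z)$. By the comparison theorem and Lemma \ref{lemm: Ran}, these are the profinite completions of the maps of Proposition \ref{prop: connectivity}. For each $\pi$-finite space $T$, they therefore induce an equivalence on spaces of maps to $T$ once $m$ is large. It follows that $Y(\tau,Z)\to\Et(Z)$ is an equivalence.
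\end{proof}

\begin{proof}[Proof of Corollary \ref{coro: cohomology}]
Only continuity remains to be checked, and we may use coefficients in $\ZZ/N$. For $m$ large, the finite group $H^i(Z,\ZZ/N)$ is $H^i(Y_m(\tau,Z),\ZZ/N)$. Homology commutes with filtered colimits. By duality, this group injects in the cohomology of the part of the colimit where $|K|$ and $|B|$ are bounded by a large enough constant. That part is indexed by a finite category. Its cohomology is computed by a double complex whose terms are finite sums of groups of continuous cochains on the categories $\cH_m(\lambda)_B(\cP)$. These categories have finitely many objects, and $\pgt$ acts on them strictly and continuously. Every cochain thus has an open stabilizer.
\end{proof}

\begin{prop}\label{prop: genus zero}
The action of Theorem \ref{theo: main} induces the usual outer action of $\pgt$ on $\pi_1\Et(\M_{0,n})$. In particular, this outer action is faithful for $n=4$.
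\end{prop}

\begin{proof}
Fix $Z=\M_{0,I}$. Let $V'_m$ be the variant of $V_m$ in which $f$ may take any finite values at the marked points, these values being added to $\Sigma(v)$. The condition $f=c$ was only needed for gluing, so all the arguments above apply to $V'_m$. The inclusions $V_m\subset V'_m$ induce a $\pgt$-equivariant equivalence between the two resulting models of $\Et(Z)$.

Take $m$ large, $K=J$ of cardinality $m$, an element $j_0\in J$, and
\[B=I\sqcup(J-\{j_0\})\sqcup\{c\}.\]
A generic $b\in\A^B$ determines a point of $V'_m(\lambda)_B$: take $C=\PP^1$, $f=\id$ and $j_0=\infty$, and let $b$ give the remaining data. Its cover consists of one sheet carrying the markings, with a tail attached over each label of $J-\{j_0\}$. This description makes sense for any $Q$. We get a $\pgt$-equivariant map $\hB\h{\pab}(B)\to Y_m'(\tau,Z)$. On fundamental groups, it is the surjection induced by the projection $\Conf_B\to\M_{0,I}$. The usual outer action is the one induced through this surjection.
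\end{proof}

\section{Main theorem in the framed case}

\subsection{Review of root stacks}

Let $X$ be a smooth stack with a normal crossings divisor. We write $X_r$ for the stack obtained by extracting an $r$-th root of each local branch of the divisor (see \cite{Ols07}). If the branches have local equations $t_1,\ldots,t_k$, it is locally the quotient of $X[t_1^{1/r},\ldots,t_k^{1/r}]$ by $\mu_r^k$. For a stack $W$ over $X$, we write $W_r$ for the pullback. The integers $r$ are ordered by divisibility. The next lemma is a version of the main result of \cite{CSST17}.

\begin{lemm}\label{lemm: roots}
If $U$ is the complement of the divisor, then $\Et(U)\to\lim_r\Et(X_r)$ is an equivalence.
\end{lemm}

\begin{proof}
By Abhyankar's lemma, a finite \'etale cover of $U$ extends uniquely to $X_r$ when $r$ is sufficiently divisible. Let $L$ be a finite local system on $X_r$, and let $j_r:U\to X_r$ be the inclusion. The stalk of $R^i(j_r)_*L$ at a point $x$ lying on $k$ branches is $H^i(\h{\ZZ}^k,L_x)$. Passing from $r$ to $rn$ multiplies this group by $n^i$. The higher direct images thus vanish in the colimit, and $\colim_rH^*(X_r,L)=H^*(U,L)$.
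\end{proof}

Let $\Fb_\tau$ be the stack of stable curves of type $\tau$ with a nonzero tangent vector at each marked point. Its boundary divisor has complement $\F_\tau$. The normal bundle of the branch corresponding to a node is the tensor product of the two tangent lines at that node. If the node is created by gluing, the tangent vectors trivialize this line bundle, and so provide an $r$-th root of it. This makes $\tau\mapsto(\Fb_\tau)_r$ into a functor from $\cG$ to stacks over $\QQ$, compatibly as $r$ varies.

In the same way, the real oriented blow-ups of the $\Fb_\tau(\CC)$ along the boundary form a functor on $\cG$. This is the model of Kimura, Stasheff and Voronov \cite{KSV95} for the surface operad, and we take it as our definition of $\cS$. A ray in a complex line determines an $r$-th root of that line, because positive real numbers have preferred roots. This gives natural maps $\cS(\tau)\to(\Fb_\tau)_r(\CC)$. By Lemma \ref{lemm: roots}, they induce an equivalence of weak modular operads
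\begin{equation}\label{eq: framed model}
\h{\cS}\simeq\lim_r\Et((\Fb_{(-)})_r).
\end{equation}
The group $\GQ$ acts on the right hand side. On the value at $\tau$, this is its natural action on $\Et(\F_\tau)$.

\subsection{Proof of Theorem \ref{theo: framed}}

We now restrict $\Lambda$ to the part lying over $\cG$, where $Z=\Mb_\tau$. Let $W_m(\lambda)\subset V_m(\lambda)$ be the open subspace on which $f$ is unramified at the marked points and on both branches of each node of $C$. These subspaces form a subfunctor. We define $W_m(\lambda)\to\Fb_\tau$ by choosing at each marked point the tangent vector $v$ with $df(v)=1/4$.

\begin{prop}\label{prop: framed Hurwitz}
The action of $\GQ$ on the functor
\[(m,\lambda,B,r)\mapsto\Et((W_m(\lambda)_B)_r)\]
extends to an action of $\pgt$.
\end{prop}

\begin{proof}
Put $X=W_m(\lambda)_B$. It is an open union of strata of $V_m(\lambda)_B$, defined by a condition on ramification indices. So $X$ is good, and $\Pi(X)$ is a full subcategory of $\cH_m(\lambda)_B$ whose definition makes sense for every $Q$. We show that $X_r$ is good and describe $\Pi(X_r)$ in the same terms.

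Let $x$ be a point of $X$ and $\nu$ a node of $C_x$. Near $\nu$, the family $\widetilde C$ is a double cover of $\A^1$. \'Etale locally it has an equation $s^2=q(f)$, where $q$ is a monic quadratic polynomial with coefficients in the functions on $X$, and $s$ is unique up to sign. Let $\Delta_\nu$ be the discriminant of $q$, and let $f_0$ be the mean of its roots. The functions $\xi_\pm=2(f-f_0\pm s)$ satisfy
\[\xi_+\xi_-=\Delta_\nu,\qquad f=f_0+(\xi_++\xi_-)/4.\]
They are coordinates at the node, and are canonical up to exchange. Near $x$, the stack $X_r$ is therefore the quotient of $X[\Delta_\nu^{1/r}]_\nu$ by $\prod_\nu\mu_r$. In particular, each stratum $T$ of $X$ has a canonical lift to $X_r$, which is a finite \'etale cover of the corresponding stratum. By our choice of tangent vectors, the gluing maps respect these lifts. We restrict to the full subcategory of $\Pi(X_r)$ on the lifted points, which is equivalent to $\Pi(X_r)$.

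On a connected component of the intersection of $T$ with a small \'etale neighborhood of $x$, each node $\nu$ either persists or is smoothed. In the first case $\Delta_\nu=0$. In the second case $\Delta_\nu=(z_i-z_j)^2$, where $i,j\in B$ label the two branch points of the double cover. The chart $X[\Delta_\nu^{1/r}]_\nu\to X_r$ pulls back to a product of $\mu_r$-torsors on this component. The factor of a persisting node is canonically trivial, and the factor of a smoothed node is the torsor of $r$-th roots of $(z_i-z_j)^2$. All of these become trivial on one finite \'etale cover of $T$. So $L(x,y)$ for $X_r$ is a finite disjoint union of copies of $L(x,y)$ for $X$. Along the stratum of $x$, the sheaf $(p_y)_*\ZZ/n$ for $X_r$ is likewise locally a finite product of copies of the one for $X$. Thus $X_r$ is good.

By Proposition \ref{prop: good}, a morphism $x\to y$ of $\Pi(X_r)$ is a pair $(e,\rho)$. Here $e$ is a morphism of $\Pi(X)$, and $\rho$ assigns to each node $\nu$ of $C_x$
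\begin{itemize}
\item an element $\rho_\nu\in\mu_r$, if $\nu$ persists along $e$;
\item an $r$-th root $\rho_\nu$ of the value of $(z_i-z_j)^2$ at $y$, if $\nu$ is smoothed.
\end{itemize}
Consider a composite $(e',\rho')\circ(e,\rho)$. If $\nu$ persists along $e$ as a node $\nu'$, the entry of the composite at $\nu$ is $\rho_\nu\rho'_{\nu'}$. Otherwise, it is the transport of $\rho_\nu$ along the path followed by the two branch points under $e'$. A gluing map assigns $1$ to each new node. The other maps coming from $m$, $\lambda$ and $B$ keep the entries of the nodes that are not discarded, and a change of $r$ raises the entries to a power.

All of this can be expressed in terms of $(Q,\theta_Q)$. The node $\nu$ is an element of a value of $e_!D_y$, that is, a connected part of degree $2$ of the restriction of $D_y$ to some $Q_{b'|_s}$. This part determines whether $\nu$ persists, and if not, it determines the blocks of $i$ and $j$. Next, let $E$ be the homotopy quotient by the transposition of the groupoid of generic objects of $Q(\{1,2\})$. In the geometric case, the function $(z_1-z_2)^2$ identifies $E$ with the fundamental groupoid of $\mathbb G_m$ and sends $\theta_Q=(0,1)$ to $1$. Hence $\mu_r=\Aut_E(\theta_Q)/r$, and the set of $r$-th roots of $(z_i-z_j)^2$ is the quotient of $\Hom_E(\theta_Q,(z_i,z_j))$ by the $r$-th powers in $\Aut_E(\theta_Q)$. Finally, transport along $e'$ is composition with the restriction of $e'$ to two labels of the branch points at its target.

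The diagram of the categories $\Pi(X_r)$ is thus the value at the geometric object of a functor on $\mathfrak C$, compatibly with the action of $\GQ$. We conclude by Proposition \ref{prop: good} and Corollary \ref{coro: transport}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo: framed}]
By Proposition \ref{prop: framed Hurwitz}, the action of $\GQ$ on the functor
\[Y^{\mathrm{fr}}(\tau)=\lim_m\ \colim_{J\subset K}\ \lim_r\ \colim_B\ \Et((W_m(\lambda)_B)_r)\]
extends to $\pgt$. There is a $\GQ$-equivariant natural map from $Y^{\mathrm{fr}}$ to the right hand side of \eqref{eq: framed model}. We check that it is an equivalence at each $\tau$.

Take $m>d$, with $d$ as in the proof of Proposition \ref{prop: connectivity}. Then $W_m(\lambda)$ is smooth over $\Mb_\tau$, so the singular curves form a normal crossings divisor in it. Let $W^\circ_m(\lambda)$ be the complement. By Lemmas \ref{lemm: Ran} and \ref{lemm: roots}, the two inner operations produce $\Et(W^\circ_m(\lambda))$. Since $H^1(C,\mathcal O(J-2I))=0$, the derivatives of $f$ at the marked points can be prescribed freely. So $W_m^\circ(\lambda)$ is open in an affine bundle over the stack of pairs $(C,K)$ with $C$ in $\F_\tau$. In this bundle, $f$ can only be constant on a component without marked points, and this happens in fiberwise codimension at least $m-d$. By Lemmas \ref{lemm: poles} and \ref{lemm: fibers}, the connectivity of
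\[\colim_{J\subset K}W_m^\circ(\lambda)\to\F_\tau\]
tends to infinity with $m$. As in the proof of Theorem \ref{theo: main}, it follows that $Y^{\mathrm{fr}}(\tau)\to\Et(\F_\tau)$ is an equivalence.

For faithfulness, observe that the inclusions of $W_m^\circ(\lambda)_B$ in $(W_m(\lambda)_B)_r$ and in $V_m(\tau,\M_\tau,J\subset K)_B$ are described on exit path categories in terms of $Q$. Hence $\Et(\F_\tau)\to\Et(\M_\tau)$ is $\pgt$-equivariant. It is surjective on fundamental groups. An element of $\pgt$ that acts trivially up to homotopy on $\h{\cS}(0,4)$ thus has trivial outer action on $\pi_1\Et(\M_{0,4})$. By Proposition \ref{prop: genus zero}, it is the identity.
\end{proof}

\begin{rem}
We have not computed the full group of homotopy automorphisms of either modular operad. Our construction also leaves out annuli, as well as those forgetful maps between compactified moduli spaces that contract a component.
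\end{rem}

\end{document}
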